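\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Jac}{{\rm Jac}\,}
\newcommand{\End}{{\rm End}\,}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cM}{{\cal M}}
\newcommand{\ov}{\overline}
\newcommand{\ra}{\rightarrow}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{pf}{\noindent{\it Proof:}\/ }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\bf Isogenies for curves of large genus}\\
{\bf and the Coleman--Oort problem in characteristic $p$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\\

\noindent
An arithmetic-geometric mean for curves of genus $g$ requires a family of
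jacobians which is preserved by a Hecke correspondence. The simplest candidates
are the families isogenous to the $g$-th power of a varying elliptic curve.
Over the complex numbers the Coleman--Oort conjecture excludes them in large
genus. We exclude them in every odd characteristic $p$, for isogenies of
arbitrary degree prime to $p$: the genus is bounded in terms of $p$ alone, and is
less than $2p^2$ when $p\geq 17$. The same bound holds for Shimura curves over
$\QQ$, and for the good reductions of Shimura varieties which contain such
curves. More generally, if an abelian variety has one supersingular
specialization, then only finitely many of its powers are prime-to-$p$ isogenous
to jacobians over the algebraic closure. This also gives genus bounds for complex
families which are not special. The proofs compare the height of a family of
curves with the depth of the dual trees of its supersingular fibers.

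\section{Introduction}

Donagi and Livn\'e \cite{dl} constructed an arithmetic-geometric mean for curves
of genus $3$, and proved that the general curve of genus $g\geq4$ has none, because the
Torelli locus is not stable under Hecke correspondences. Their theorem leaves room
for smaller families of jacobians which are stable. The most direct way to look
for one is to take an elliptic curve $E$ with variable modulus and to ask for a
curve $C$ with $\Jac(C)$ isogenous to $E^g$, so that Gauss's iteration on $E$
acts on the whole family. Jacobians which split in this way are also the subject
of questions of Ekedahl and Serre \cite{es}.

Over the complex numbers this is a case of the Coleman--Oort conjecture, which
says that for large $g$ no special subvariety of positive dimension is generically
contained in the Torelli locus (see \cite{mo}). Powers of elliptic curves were
studied by Kukulies \cite{kuk} and by Lu and Zuo \cite{lz}, and a recent preprint
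of Chen \cite{chen} proves the conjecture for $g\geq1000$. The arguments of
\cite{lz} and \cite{chen} rest on Hodge theory and on the Miyaoka--Yau inequality,
and are not available in characteristic $p$. Nor does the complex statement imply
the one in characteristic $p$, since a family of jacobians need not remain a
family of jacobians when it is lifted along the Shimura variety.

In this article we prove three results. First, suppose that $p$ is odd, that $E$
is not defined over $\ov{\FF}_p$, and that $\Jac(C)$ is isogenous to $E^g$ by an
isogeny of degree prime to $p$. Then
\[ g<2p^2 \quad (p\geq17), \qquad\qquad g<10^{13}\quad (p\leq 13). \]
The same holds for powers of abelian surfaces with quaternionic multiplication
(Theorem~\ref{modular}). This gives the Coleman--Oort statement in characteristic
$p$ for these curves, for the Shimura varieties with good reduction which contain
them, and for all their prime-to-$p$ Hecke translates (Corollary~\ref{shimura}).

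Second, no Shimura variety is needed for the genus to be bounded. Fix finitely
many abelian varieties in characteristic $p$ which specialize simultaneously to
supersingular ones. Then the curves whose jacobians are prime-to-$p$ isogenous to
products of copies of them have bounded genus (Theorem~\ref{general}). Serre
\cite{ser}, building on work of Tsfasman and Vl\u{a}du\c{t}, proved a theorem of
this shape for curves and isogenies over a fixed finite field. Here the ground
field is algebraically closed.

Third, we obtain a similar bound for complex families with a CM fiber
(Theorem~\ref{complex}). Such families are usually not special, so the
Coleman--Oort conjecture says nothing about them.

The closest earlier argument is that of Kukulies. He reduces modulo $p$, uses
point counts to force many nodes in the fibers, and compares the number of nodes
with the height. His bound depends on the base curve of the family, whose genus
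grows with the degree of the isogeny. We keep his plan and remove this dependence.
To do so we use only the supersingular fibers, which by an observation of Ihara
\cite{iha} stay rational over a fixed field at every level prime to $p$. These
fibers have only $O(g)$ nodes, which is too few. However, rationality bounds
the valency of their dual trees, so the trees have depth at least of order
$\log g$. Zhang's admissible pairing \cite{zh1} detects this depth.

We do not settle the whole Coleman--Oort problem in characteristic $p$. The
method needs a supersingular fiber, so it does not allow a constant ordinary
factor, and it does not treat isogenies of degree divisible by $p$.

Throughout, $p$ is an odd prime. A jacobian is the jacobian of a smooth connected
projective curve of genus at least $2$. We write $A\sim_p B$ if there is an
isogeny of degree prime to $p$ between $A$ and $B$ over the algebraic closure of
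the ground field. It is not required to respect polarizations.

\section{Preliminaries}\label{prel}

\noindent{\bf Jacobians.} We will use the following standard facts.
\begin{enumerate}
\item A curve has stable reduction if and only if its jacobian has semistable
reduction \cite{dm}. If the jacobian has good reduction, then the stable fiber is
of compact type. Its dual graph is then a tree whose leaves have positive genus,
and its jacobian is the polarized product of the jacobians of the components. In
particular the fiber is smooth if its polarized jacobian is indecomposable.

\item Let $K$ be a field of characteristic $\neq2$. If a principally polarized
abelian variety over $K$ becomes a jacobian over $\ov{K}$, then it becomes one
over a separable extension of degree at most $2$. Indeed, by Torelli's theorem
the corresponding fiber of the morphism of stacks $\cM_g\ra\cA_g$ is a finite
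$K$-scheme with one or two geometric points. Its reduction is \'etale, because
this morphism is unramified away from the hyperelliptic locus, and so is its
restriction to that locus (\cite{os}, \cite{lan}).

\item Let $\ell\geq3$ be a prime invertible in $K$, and suppose that the
$\ell$-torsion points of an abelian variety $A$ are rational over $K$. Then all
endomorphisms of $A$, and hence all homomorphisms $A\ra A^\vee$, are defined over
$K$ \cite{sil}. By Raynaud's criterion, $A$ is semistable at every discrete
valuation of residue characteristic $\neq\ell$.
\end{enumerate}

\begin{lemma}\label{special}
Let $A_1,\dots,A_r$ be abelian schemes over an integral noetherian scheme, and let
$A$ be their product. Let $\xi$ be a geometric generic point and $\sigma$ a
geometric point of characteristic $p$. Suppose that specialization induces an
isomorphism
\[ \End(A_\xi)\otimes\ZZ_{(p)}\simeq\End(A_\sigma)\otimes\ZZ_{(p)}. \]
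If some jacobian is $\sim_p\prod A_{i,\xi}^{m_i}$, then some jacobian is
$\sim_p\prod A_{i,\sigma}^{m_i}$.
\end{lemma}
\begin{pf}
We may work over a valuation ring with algebraically closed fraction field which
joins $\xi$ to $\sigma$. The given jacobian is the quotient of
$\prod A_{i,\xi}^{m_i}$ by a subgroup of order prime to $p$. It therefore extends
to a principally polarized abelian scheme $J$, and
$J_\sigma\sim_p\prod A_{i,\sigma}^{m_i}$.

By hypothesis the cokernel of $\End(J_\xi)\ra\End(J_\sigma)$ is finite of order
prime to $p$. It has no torsion of order $n$ prime to $p$, because $J[n]$ is
\'etale. Hence it is zero. A polarized decomposition is the same thing as a
nontrivial idempotent fixed by the Rosati involution, so $J_\sigma$ is
indecomposable. It is a jacobian by fact 1.
\end{pf}

\noindent{\bf Heights.} Let $B$ be a smooth projective curve over an
algebraically closed field. The height $h(A)$ of a semistable abelian variety over
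its function field is the degree of the Hodge bundle of the N\'eron model. It is
nonnegative, additive on products and invariant under isogenies of degree prime to
the characteristic. A finite base change multiplies it by the degree. Over a finite
field we compute heights after extending the constants.

Let $X$ be a stable curve of compact type and of genus $g$. Each node $e$ divides
$X$ into two parts, of genera $g_e$ and $g-g_e$. Put
\[ W(X)=\sum_e g_e(g-g_e). \]

\begin{lemma}\label{height}
Let $X\ra B$ be a stable curve of genus $g\geq2$ with smooth generic fiber $C$.
Then
\[ \sum_y W(X_y)\leq 3g\,h(\Jac C), \]
where $y$ runs over the points whose fiber is of compact type.
\end{lemma}
\begin{pf}
This is a consequence of Zhang's theory, which holds in any characteristic. Let
$\omega$ be the relative dualizing sheaf. Let $l_e\geq1$ be the thickness of the
node $e$, and let $\delta_y$ be the sum of the thicknesses in $X_y$. Noether's
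formula reads $12h(\Jac C)=\omega^2+\sum\delta_y$. By \cite[Sections 4 and 5]{zh1},
\[ \omega^2=\omega_a^2+\sum_y\epsilon_y,\qquad \omega_a^2\geq0,\qquad
   \epsilon_y\geq0, \]
where $\omega_a$ is the admissible dualizing sheaf and $\epsilon_y$ is an
invariant of the metrized dual graph of $X_y$. For a tree it is
\[ \epsilon_y=\sum_e\Big(\frac{4g_e(g-g_e)}{g}-1\Big)l_e \]
(see \cite[Section 4.4]{zh2}). Thus $\epsilon_y+\delta_y\geq 4W(X_y)/g$ for fibers
of compact type, and all the remaining terms are nonnegative.
\end{pf}

\noindent{\bf Trees.} The next lemma shows that for the curves we will meet,
$W(X)/g^2$ tends to infinity with $g$.

\begin{lemma}\label{tree}
Let $q$ be a power of $p$. Let $X$ be a stable curve of compact type and of genus
$g$ over $\FF_{q^2}$, such that the Frobenius endomorphism of its jacobian is
multiplication by $q$. If $W(X)\leq Dg^2/2$, then for every integer $n>D$
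\begin{equation}\label{bound}
 g\ \leq\ \frac{q-1}{2}\,(q^2+2)^{n-1}\,\frac{n}{n-D}\,.
\end{equation}
\end{lemma}
\begin{pf}
Let $X_v$ be the geometric components and $g_v$ their genera. Frobenius permutes
the summands of $H^1(X)=\bigoplus H^1(X_v)$ as it permutes the components. Being
a scalar, it fixes every component of positive genus, and hence every leaf of the
dual tree. So it acts trivially on the tree, and all components and nodes are
defined over $\FF_{q^2}$. The trace formula gives
\[ \#X_v(\FF_{q^2})=q^2+1-2qg_v. \]
It follows that every vertex has valency at most $q^2+1$. Since this number of
points is nonnegative and $q$ is odd, it also follows that $g_v\leq(q-1)/2$.

Choose a vertex $o$ which minimizes $\sum_v g_v\,d(o,v)$, where $d$ is the
distance in the tree. Each branch at $o$ has total genus at most $g/2$, since
otherwise a step into that branch would decrease the sum. Take $g_e$ to be the
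genus of the side of $e$ which does not contain $o$. Then $g-g_e\geq g/2$, and
\[ W(X)\geq\frac g2\sum_e g_e=\frac g2\sum_v g_v\,d(o,v). \]
Hence $\sum g_v\,d(o,v)\leq Dg$, and the vertices at distance less than $n$ from
$o$ have total genus at least $g(1-D/n)$. There are at most $(q^2+2)^{n-1}$ of
them. This proves (\ref{bound}).
\end{pf}

\section{The descent construction}\label{descent}

We start with the following data, in which $q$ is an even power of $p$.
\begin{itemize}
\item A smooth projective geometrically connected curve $T$ over $\FF_q$, with
function field $K$.
\item Nonzero semistable abelian varieties $A_1,\dots,A_r$ over $K$, with product
$A$, such that all homomorphisms $A\ra A^\vee$ over $\ov{K}$ are defined over $K$.
\item A nonempty set $\Sigma\subset T(\FF_q)$, at each point of which $A$ has good
reduction with Frobenius endomorphism $\sqrt q$ or $-\sqrt q$.
\end{itemize}
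Put
\begin{equation}\label{D}
 \eta=\max_i\frac{h(A_i)}{\dim A_i}\,,\qquad\qquad D=\frac{12\,\eta}{\#\Sigma}\,.
\end{equation}

Let $C$ be a curve of genus $g$ over $\ov{K}$ with $\Jac(C)\sim_p P$, where
$P=\prod A_i^{m_i}$. We construct a model of $C$ in two steps.

Write $\Jac(C)=P/G$, where $G\subset P[N](\ov{K})$ and $N$ is prime to $p$. Let
$K_1\subset K(P[N])$ be the fixed field of the stabilizer of $G$, and put
$d=[K_1:K]$. The quotient $J=P/G$ is defined over $K_1$. So is its principal
polarization, since its pullback $P\ra P^\vee$ is defined over $K$. We have no
control over $d$. However, the Galois extension $K(P[N])/K$ is unramified over
$\Sigma$, and the Frobenius elements there act on $P[N]$ by scalars, which
preserve every subgroup. Therefore {\em the points of $\Sigma$ split completely in
$K_1$}. They give $d\cdot\#\Sigma$ places with residue field $\FF_q$.

By fact 2 there is a separable extension of $K_1$ of degree at most $2$ over which
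$C$ has a model with jacobian $J$. Let $K_2$ be its compositum with $\FF_{q^2}$.
Every place of $K_2$ over $\Sigma$ has residue field $\FF_{q^2}$, so $K_2$ is the
function field of a smooth projective geometrically connected curve $B$ over
$\FF_{q^2}$. By fact 1 our model extends to a stable curve $X\ra B$. It has the
following properties.
\begin{enumerate}
\item[(a)] $B$ has at least $d\cdot\#\Sigma$ points over $\Sigma$, and they are
all rational.
\item[(b)] At each such point $y$ the fiber $X_y$ is of compact type. Its jacobian
is isogenous over $\FF_{q^2}$ to $P_y$, and so has Frobenius endomorphism $q$.
\item[(c)] The geometric degree of $B\ra T$ is at most $2d$. Hence the height of
$J$ over $B$ is at most $2dg\eta$.
\end{enumerate}

\begin{proposition}\label{main}
If $C$ is a curve of genus $g$ over $\ov{K}$ and
$\Jac(C)\sim_p\prod A_i^{m_i}$ for some $m_i\geq0$, then $g$ satisfies
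{\rm(\ref{bound})} for every integer $n>D$, with $D$ as in {\rm(\ref{D})}.
\end{proposition}
\begin{pf}
By Lemma~\ref{height} and (c), the sum of the $W(X_y)$ over the points above
$\Sigma$ is at most $6dg^2\eta$. By (a), one of these points satisfies
\[ W(X_y)\leq\frac{6dg^2\eta}{d\cdot\#\Sigma}=\frac{Dg^2}{2}\,. \]
By (b), Lemma~\ref{tree} applies to this fiber.
\end{pf}

\section{The modular case}

We call an abelian variety over an algebraically closed field of characteristic
$p$ {\em modular} if it is not defined over $\ov{\FF}_p$ and is of one of the
following two kinds:
\begin{itemize}
\item an elliptic curve;
\item an abelian surface with an action of a maximal order in an indefinite
quaternion division algebra over $\QQ$ of discriminant prime to $p$.
\end{itemize}
Up to extension of the ground field, such a variety $A$ is the generic fiber of
the universal family over a modular curve or a Shimura curve in characteristic
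$p$. We take full level $N\geq3$, with $N$ prime to $p$ and to the discriminant.
Then $A$ is semistable.

We use the model of this curve over $\FF_{p^2}$ in which the level structures are
isomorphisms of $A[N]$ with a fixed module on which Frobenius acts by $-p$
(cf.\ \cite{iha}). Each supersingular fiber is a supersingular elliptic curve or
the square of one. It descends to $\FF_{p^2}$, with all its endomorphisms, so that
its Frobenius is $-p$, and then all its level structures are rational. Thus every
supersingular point is rational over $\FF_{p^2}$, and the fiber there has Frobenius
$-p$. Let $T$ be a component of the complete curve and $\Sigma$ its set of
supersingular points. The Hasse invariant is a section of $\omega^{p-1}$, where
$\omega$ is a line bundle of degree $h(A)/\dim A>0$. It vanishes exactly on
$\Sigma$, with simple zeros (\cite[12.4]{km}, \cite{kas}). Hence
\[ \#\Sigma=(p-1)\,h(A)/\dim A. \]
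The generic fiber has a polarization over the function field, and its only
endomorphisms are the prescribed ones. So we have the data of
Section~\ref{descent}, with $q=p^2$ and $D=12/(p-1)$.

\begin{theorem}\label{modular}
Let $A$ be a modular abelian variety in characteristic $p$, and let $C$ be a curve
of genus $g$ with $\Jac(C)\sim_p A^m$. If $p\geq17$, then
\[ g\leq\frac{p^2-1}{2}\cdot\frac{p-1}{p-13}<2p^2. \]
If $p\leq13$, then $g<10^{13}$.
\end{theorem}
\begin{pf}
Apply Proposition~\ref{main}. For $p\geq17$ we have $D<1$, and we take $n=1$. For
$p=3,5,7,11,13$ we take $n=7,4,3,2,2$ respectively. The largest of the five
resulting bounds is the first, which is $4\cdot83^6\cdot7<10^{13}$.
\end{pf}

Now consider a Shimura variety of Hodge type with hyperspecial level at $p$. Let
$S$ be the geometric special fiber of its integral canonical model, and $A\ra S$
the universal abelian scheme. Assume that
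\begin{equation}\label{contains}
\mbox{some fiber of $A$ is $\sim_p$ a power of a modular abelian variety.}
\end{equation}
This holds for the Siegel varieties, for the Hilbert and Hilbert--Siegel
varieties of totally real fields unramified at $p$, and for the unitary varieties
of hyperbolic hermitian forms over CM fields unramified at $p$. Indeed, they have
fibers $E^a\otimes{\cal O}$, with ${\cal O}$ the ring of integers of the field.

\begin{corollary}\label{shimura}
Assume {\rm(\ref{contains})}, and let $\xi$ be the generic point of a component of
$S$. Then no jacobian of dimension $g\geq\max(2p^2,10^{13})$ is
$\sim_p A_\xi^m$. In particular, if $A$ itself is principally polarized of such a
dimension, then no component of a prime-to-$p$ Hecke translate of the image of $S$
in $\cA_g$ is generically contained in the Torelli locus.
\end{corollary}
\begin{pf}
Suppose there is such a jacobian. It spreads out to a family of jacobians over a
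cover of a nonempty open set $U\subset S$. The point in (\ref{contains}) is
ordinary, so its closure contains an ordinary closed point. The prime-to-$p$ Hecke
orbit of an ordinary closed point is Zariski dense in $S$ \cite{vh}. Hence $U$
contains a prime-to-$p$ Hecke translate of the point in (\ref{contains}). The
jacobian over that translate contradicts Theorem~\ref{modular}.
\end{pf}

\begin{remark}{\rm
For large $p$ the bound of Theorem~\ref{modular} is asymptotic to $p^2/2$. This
is the limit of the method: smooth superspecial curves of genus $p(p-1)/2$ exist
(this is the largest possible genus, by Ekedahl \cite{eke}), and for them $W=0$.}
\end{remark}

Theorem~\ref{modular} concerns genera which are large with respect to $p$. In
the opposite range one can transfer the complex result, by an argument close in
spirit to the use of jets in \cite{uy}. This is the only place where we use the
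preprint \cite{chen}. Its Theorem 1.1 states that for $g\geq1000$ no special
subvariety of positive dimension lies in the closed Torelli locus and contains a
jacobian.

\begin{proposition}
Fix $g\geq1000$. There are only finitely many primes $p$ for which a jacobian in
characteristic $p$ is $\sim_pE^g$, with $E$ an elliptic curve not defined over
$\ov{\FF}_p$.
\end{proposition}
\begin{pf}
We may take $E$ to be the Legendre curve over $\FF_p(x)$. By fact 2 the curve $C$,
with a level $4$ structure, is defined over the separable closure of $\FF_p(x)$,
to which $d/dx$ extends. An isogeny of degree prime to $p$ identifies de Rham
cohomologies, together with their Hodge filtrations and connections. So $C$ has a
basis of regular differentials $\omega_i$ such that the classes $\omega_i$,
$\nabla\omega_i$ form a basis of $H^1_{\rm dR}(C)$ and
\[ x(1-x)\nabla^2\omega_i+(1-2x)\nabla\omega_i-\tfrac14\omega_i=0. \]
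On finitely many affine charts of the moduli scheme over $\ZZ[1/2]$, these
conditions are algebraic differential equations and inequations which do not
depend on $p$. Suppose they are solvable for infinitely many $p$. An ultraproduct
gives a solution in a differential field of characteristic $0$. By Seidenberg's
embedding theorem \cite{sei} there is then a solution in holomorphic functions on a
disc.

We obtain a family of smooth complex curves for which $H^{1,0}$ is spanned by
classes $a_i+\tau(x)b_i$. Here $a_1,b_1,\dots,a_g,b_g$ is a flat complex basis of
$H^1$ and $\tau$ is nonconstant. So the period image is an open piece of an
algebraic curve in the lagrangian grassmannian, and its tangent vector $\theta$ is
an isomorphism $H^{1,0}\ra H^{0,1}$. By the Ax--Lindemann theorem \cite{pt}, its
image in $\cA_g$ lies in a weakly special subvariety $Z$ of the closed Torelli
locus.

By definition $Z$ is the image of $X_1\times\{x_2\}$, where $X_1\times X_2$ is a
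splitting of the domain of a Shimura subdatum. Let $\theta'$ be tangent to $X_2$.
Its complex conjugate $\ov{\theta'}$ commutes with $\theta$ and kills $H^{1,0}$.
So it also kills $\theta(H^{1,0})=H^{0,1}$, and $\theta'=0$. Thus $X_2$ is a point
and $Z$ is special, contrary to \cite{chen}.
\end{pf}

\section{The general case in characteristic $p$}

The number of supersingular points mattered only for the size of the bound. One
such point suffices, over a base of any dimension.

\begin{theorem}\label{general}
Let $A_1,\dots,A_r$ be abelian schemes over an integral variety $S$ over
$\ov{\FF}_p$, with geometric generic point $\xi$. Suppose that their fibers over
some closed point $s$ are all supersingular. Then the curves $C$ which satisfy
\[ \Jac(C)\sim_p A_{1,\xi}^{m_1}\times\dots\times A_{r,\xi}^{m_r} \]
for some $m_1,\dots,m_r\geq0$ have bounded genus.
\end{theorem}
\begin{pf}
Put $A=\prod A_i$ and choose an odd prime $\ell\neq p$. If $S$ is a point we
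replace it by a line. After an alteration \cite{dj}, a finite \'etale cover and
shrinking around a point over $s$, we may assume that $S$ is smooth and affine and
that $A[\ell]$ is constant. Then fact 3 applies to all fibers.

Suppose first that $S$ is a curve, and let $T$ be its smooth completion. Over a
large enough finite field, $T$, $s$, the $A_i$ and their $\ell$-torsion points are all
defined, and the Frobenius of $A_s$ is an integer. Proposition~\ref{main} applies
with $\Sigma=\{s\}$.

Now let $\dim S\geq2$ and put $R=\End(A_\xi)$. By Lemma~\ref{special} it suffices
to find one irreducible curve $T\subset S$ through $s$, with geometric generic
point $\sigma$, such that $\End(A_\sigma)=R$. We claim that a general complete
intersection of hypersurfaces of large degree through $s$ has this property.

The image $\Pi$ of $\pi_1(S)$ in the automorphism group of the $\ell$-adic Tate
module is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Let
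$S'\ra S$ be the corresponding connected finite \'etale cover. By Bertini's theorem
\cite[6.3]{jou}, the inverse image of a general $T$ in $S'$ is irreducible. Hence
the monodromy group over the smooth part of $T$ is also $\Pi$. Descend $S$, $T$,
$A$ and the level structure to a common finite field. The two arithmetic fundamental
groups surject onto the Galois group of that field and have the same geometric
image, so they have the same image. By Zarhin's theorem \cite{zar} (the Tate
conjecture for endomorphisms over finitely generated fields of odd
characteristic), we get $\End(A_\sigma)\otimes\QQ=R\otimes\QQ$.

It follows that $\End(A_\sigma)$ is contained in the lattice $R^\sharp$ dual to $R$
under the trace form. Choose representatives $\phi$ of the finitely many nonzero
classes in $R^\sharp/R$, and a positive integer $n$ with $nR^\sharp\subset R$. The
set of points of $S$ at which $\phi$ is an endomorphism is the set where $n\phi$
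kills the finite flat group scheme $A[n]$. It is a proper closed subset, so it
does not contain a general $T$. Hence $\End(A_\sigma)=R$.
\end{pf}

\begin{remark}{\rm
The theorem applies to every component of the reduction of a Shimura variety of
Hodge type which contains a supersingular point, whether or not (\ref{contains})
holds. The bound then depends on the variety. In the generality of
Theorem~\ref{general} the condition on the degree cannot be dropped: the hermitian
curves $y^q+y=x^{q+1}$ have unbounded genus, and their jacobians are isogenous to
powers of one supersingular elliptic curve.}
\end{remark}

\section{The case of characteristic $0$}

Let $A_1,\dots,A_r$ be abelian schemes over a smooth connected complex variety
$S$, with product $A$ and geometric generic point $\xi$. We say that $A$ is
{\em rigid} if $\End(A_\xi)\otimes\QQ$ is the full commutant of the connected
algebraic monodromy group in the endomorphisms of the first rational homology. This
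holds for any product of elliptic curves with nonconstant moduli, and whenever the
monodromy is Zariski dense in the symplectic group.

\begin{theorem}\label{complex}
Suppose that $A$ is rigid and has a fiber of CM type. Then there is a set of
primes $p$ of positive density, for each of which the curves $C$ satisfying
$\Jac(C)\sim_p\prod A_{i,\xi}^{m_i}$ for some $m_i\geq0$ have bounded genus. In
particular the genus is bounded if the degree of the isogeny is a power of $2$, or
is composed of primes from any fixed finite set.
\end{theorem}
\begin{pf}
Pass to a finite cover so that $A[3]$ is constant. Spread out over a finitely
generated domain $\Lambda$ the following data: $S$ with a normal crossings
compactification, the $A_i$ with their level structures, the ring
$R=\End(A_\xi)$, and the CM point $s$ with its complex multiplication. We localize
$\Lambda$ so that the compactification and its boundary strata are smooth, the fibers of
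$S$ are geometrically connected, and $6$ is invertible. We also invert the finitely
many primes at which the order $R$ is not maximal. Every sufficiently large prime
is still the residue characteristic of a closed point of ${\rm Spec}\,\Lambda$.

Let $L$ be the Galois closure of the compositum of the CM fields acting on $A_s$.
Take a large prime $p$ whose Frobenius in $L$ is complex conjugation. Such primes
have positive density. Let $S_p$ be a geometric fiber of $S$ over a closed point of
characteristic $p$, and $\sigma$ its geometric generic point.

The $p$-divisible group of the reduction of $A_s$ is isogenous to a product of
isoclinic groups, one for each prime over $p$ in the CM fields. Duality permutes
these factors as complex conjugation permutes the primes. By the choice of $p$ it
fixes each of them, so all slopes are $1/2$. Thus $A$ has a supersingular fiber over
$S_p$, and Theorem~\ref{general} applies there.

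The $3$-adic monodromy group of $A$ is a pro-$3$ group. By Grothendieck's
specialization theorem for the prime-to-$p$ fundamental group, it is the same over
$S_p$ as over $S$. Rigidity now gives $\End(A_\sigma)\otimes\QQ=R\otimes\QQ$. Since
$R$ is maximal at $p$, we get
$\End(A_\sigma)\otimes\ZZ_{(p)}=R\otimes\ZZ_{(p)}$. By Lemma~\ref{special}, each
curve $C$ as in the statement gives a curve of the same genus in characteristic
$p$, with jacobian $\sim_p\prod A_{i,\sigma}^{m_i}$. That genus is bounded.
\end{pf}

For example, let $j_1,\dots,j_r$ be nonconstant complex polynomials which vanish at
$0$. Let $t$ be very general, and let $E_i$ be the elliptic curve with invariant
$j_i(t)$. Then only finitely many of the products
$E_1^{m_1}\times\dots\times E_r^{m_r}$ can be joined to a jacobian by a chain of
$2$-isogenies. For $r\geq2$ and general $j_i$ these products do not form a special
subvariety, so this is not a case of the Coleman--Oort conjecture.

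\end{document}
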